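# The number of elliptic curves with bounded modular degree

Claude

*Autonomous unpublished manuscript*

Each isogeny class of elliptic curves over $\mathbb Q$ of conductor $N$ contains one optimal curve $E$. The degree $m_E$ of its parametrization $X_0(N)\to E$ is its modular degree. Degree one occurs twelve times, at the levels where $X_0(N)$ has genus one. Bars [2] classified the maps of degree two from $X_0(N)$ to elliptic curves, and Derickx, Jeon, Kwon and Orlić [8] have reached every degree up to $100$. At the other extreme, Frey's conjecture $m_E\ll N^{2+\epsilon}$ is closely tied to the $abc$ conjecture [18]. Watkins [22] studied the distribution of modular degrees numerically and compared them with class numbers.

We consider the number $\mathcal M(X)$ of optimal curves with $m_E\le X$. Watkins' bound $m_E\gg N^{7/6-\epsilon}$ [23] and the Duke–Kowalski bound for the number of curves of bounded conductor [9] give $\mathcal M(X)\ll X^{6/7+\epsilon}$. We know of no earlier asymptotic formula. We prove one here, and apply it to congruence primes and to ranks.

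Write $E$ uniquely as $y^2=f(x)=x^3+Ax+B$, where $(A,B)\in\mathbb Z^2$ is primitive: no prime has both $p^4\mid A$ and $p^6\mid B$. Put
$$\Delta=4A^3+27B^2,\qquad T=\max(|A|^{1/2},|B|^{1/3}),\qquad n=\frac{16|\Delta|}N,\qquad \rho=\frac{T^6}N .$$
Then $n$ is an integer and $\rho\gg n$. Define $\lambda\mid 6$ by $16|\Delta|=\lambda^{12}|\Delta_{\min}|$, and let $V=\frac12\int_{\mathbb C}|f|^{-1}$ be the covolume of the period lattice of $dx/2y$. For optimal $E$, the formula of Shimura and Zagier (see [23], [25]) is
$$m_E=c_E^2\,m(E),\qquad m(E)=\frac{N\,L(E)}{2\pi\lambda^2V}. \tag{1}$$
Here $c_E$ is the Manin constant, and $L(E)=\prod_pL_p$ is the imprimitive symmetric square $L$-value at the edge of the critical strip. For good, multiplicative and additive reduction respectively,
$$L_p=\frac{p^3}{(p-1)((p+1)^2-a_p^2)},\qquad L_p=\frac1{1-p^{-2}},\qquad L_p=1.$$
We use (1) to define $m(E)$ for every curve. It factors as
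$$m(E)=\Phi_\infty\prod_p\Phi_p,\qquad \Phi_\infty=\frac{8|\Delta|}{\pi V},\qquad \Phi_p=L_p\,p^{-v_p(n\lambda^2)}.$$
The function $\Phi_\infty$ is defined for real pairs with $\Delta\neq0$. The function $\Phi_p$ is defined on the set $\Omega_p\subset\mathbb Z_p^2$ of primitive pairs with $\Delta\ne0$, and we give $\mathbb Z_p^2$ Haar measure $1$. A typical curve has $m(E)$ of size $T^7$, and about $Y^5$ curves have $T\le Y$, which suggests the exponent $5/7$.

**Theorem 1.** *For large $X$,*
$$\mathcal M(X)=CX^{5/7}+O\Big(X^{5/7}\frac{\log\log X}{\log X}\Big),\qquad C=\operatorname{area}\{\Phi_\infty\le1\}\prod_p\int_{\Omega_p}\Phi_p^{-5/7}>0 .$$
*The same formula holds for semistable curves, with each $\Omega_p$ restricted to the pairs having semistable reduction.*

The main difficulty is that a curve of large height can have small modular degree if its conductor is unusually small. The next theorem controls such curves. It is essential that its exponent exceeds $5/7=0.7142\ldots$

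**Theorem 2.** *Uniformly for $Y,R\ge1$, the number of elliptic curves over $\mathbb Q$ with $T\le Y$ and $\rho\ge R$ is $O(Y^5R^{-0.715})$.*

The first assertion of Theorem 1 uses the equality $c_E=\pm1$ for optimal curves, proved in the recent preprint of Chi, Liu and Nie [6]. For semistable curves this is a theorem of Česnavičius [4], and $c_E$ is always a nonzero integer [10]. Thus the semistable formula, the estimate $\mathcal M(X)\asymp X^{5/7}$, and Corollary 4 below are independent of [6].

Shankar, Shankar and Wang [19] and Cowan [7] give estimates of the kind in Theorem 2 when the height is at most a restricted power of the conductor. Jeong, Oh and Park [15] derive a stronger estimate in the full range from Vojta's truncated height inequality, a proof of which has been announced by OpenAI. We use neither that inequality nor $abc$.

**Corollary 3.** *For large $m$, there are $O(m^{5/7}\log\log m/\log m)$ optimal curves of modular degree $m$. When optimal curves are ordered by modular degree, almost all of their newforms are congruent, modulo some odd prime, to an orthogonal integral cusp form of the same weight and level.*

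**Corollary 4.** *Optimal elliptic curves over $\mathbb Q$, ordered by modular degree, have bounded average rank.*

The passage from complex moments to a counting function, and the treatment of odd parts in Corollary 3, follow Soundararajan's method for class numbers [21]. Our moment formula is an analogue of one of Granville and Soundararajan [14].

**Proof of Theorem 1.** We assume Theorem 2, whose proof is independent and comes next. For the semistable assertion, restrict the curves and the sets $\Omega_p$ throughout.

*The random model.* For $p\ge5$, the densities of the Kodaira types [19, Table 1] give
$$\operatorname{meas}\{(A,B)\in\Omega_p: v_p(n)=j\}\ll p^{-j-1}\qquad(j\ge1). \tag{2}$$
The bound also holds for $p=2,3$. There, primitivity bounds $v_p(B)$ once $j$ is large, so $A$ determines $O(1)$ classes for $B$ modulo $p^j$. By Tate's algorithm, for every $j\geq0$ the set in (2) is a union of classes modulo $p^{O(j+1)}$, and $\Phi_p$ is constant on each class.

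At good primes, $\log L_p=(a_p^2-p)/p^2+O(p^{-2})$. For odd $p$, expanding the square gives
$$\sum_{A,B\bmod p}\Big(\sum_{x\bmod p}\Big(\frac{f(x)}p\Big)\Big)^2=p^2(p-1).$$
Hence $\log L_p$ is $O(1/p)$ and has mean $O(p^{-2})$. With (2), this shows that for fixed $0\le\sigma<1$ and all real $\tau$,
$$\int_{\Omega_p}\Phi_p^{-\sigma}=1+O(p^{\sigma-2}),\qquad \int_{\Omega_p}\Phi_p^{i\tau}=1+O\Big(\frac{1+\tau^2}{p^2}\Big). \tag{3}$$
The means and variances of $\log\Phi_p$ are absolutely summable, so $\Phi=\prod_p\Phi_p$ converges almost everywhere on $\Omega=\prod_p\Omega_p$. By (3) and uniform integrability, the integrals of $\Phi^{-\sigma}$ and $\Phi^{i\tau}$ are the products of the local integrals.

At the real place,
$$V\asymp T^{-1}\log(2+T^6/|\Delta|),\qquad \Phi_\infty(t^2A,t^3B)=t^7\Phi_\infty(A,B)\quad(t>0).$$
For fixed $A$, the real $B$ with $Y/2<T\le Y$ and $|\Delta|\le\eta Y^6$ fill $O(1)$ intervals of total length
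$$O(\eta Y^3). \tag{4}$$
Consequently $\int_{T>Y}\Phi_\infty^{-3/4}\,dA\,dB\ll Y^{-1/4}$, and $0<C<\infty$. By homogeneity, the subset of $\mathbb R^2\times\Omega$ where $\Phi_\infty\Phi\le X$ has measure exactly $CX^{5/7}$. On $T>Y$ we bound its indicator by $(X/\Phi_\infty\Phi)^{3/4}$, obtaining
$$\operatorname{meas}\{T\le Y,\ \Phi_\infty\Phi\le X\}=CX^{5/7}+O(X^{3/4}Y^{-1/4}). \tag{5}$$

*Curves of large height.* The primitive symmetric square value is $\gg1/\log N$, including for CM curves [23]. It differs from $L(E)$ only by Euler factors at primes with $p^2\mid N$. Thus $L(E)\gg(\log N)^{-2}$ and
$$m(E)\gg NT/(\log 3T)^3.$$
Put $\mathcal L=\log X$ and $Y_j=2^jX^{1/7}$. Let $n_j$ count the curves with $m(E)\le X$ and $Y_{j-1}<T\le Y_j$. These curves have $\rho\gg2^{7j}(\mathcal L+j)^{-3}$, so Theorem 2 gives $n_j\ll X^{5/7}2^{-j/200}(\mathcal L+j)^3$. With $J=\lceil2000\log\mathcal L/\log 2\rceil$, it follows that
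$$\sum_{j>J}jn_j\ll X^{5/7}/\mathcal L. \tag{6}$$

*Complex moments.* We claim that for each $K>0$ there is a $c>0$ such that, for large $Y$ and $|\tau|\le S_Y=c\log Y/\log\log Y$,
$$\sum_{E:\,T\le Y}m(E)^{i\tau}=\int_{T\le Y}\Phi_\infty^{i\tau}\,dA\,dB\int_\Omega\Phi^{i\tau}+O\Big(\frac{Y^5}{(\log Y)^K}\Big). \tag{7}$$
Let $P=(\log Y)^{K'}$, with $K'$ large in terms of $K$. Discard the $O(Y^3)$ CM curves. The symmetric square lifts $\Pi$ of the other curves are cuspidal on $\mathrm{GL}_3$ [12]. They satisfy the Ramanujan bound and have a common archimedean component, and both their number and their conductors are $Y^{O(1)}$.

For such a family and $3/4\le\alpha<1$, Kowalski and Michel [16, Theorem 2] bound the total number of zeros in $\operatorname{Re}s\ge\alpha$, $|\operatorname{Im}s|\le 2P$ by $P^{O(1)}Y^{O(1-\alpha)}$. Fix $\alpha$ so near $1$ that only $O(Y)$ lifts have a zero there. A lift determines its curve up to isogeny and quadratic twist [9, Appendix], and isogeny classes over $\mathbb Q$ have bounded size. These exceptional lifts therefore account for $O(Y^2)$ curves.

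Put $\beta=(1-\alpha)/2$. For the remaining lifts, the Borel–Carathéodory theorem gives $\log L(s,\Pi)\ll\log Y$ in $\operatorname{Re}s\ge1-\beta$, $|\operatorname{Im}s|\le P$. Apply Perron's formula to $\log L(1+s,\Pi)$ with length and height $P$, and shift to $\operatorname{Re}s=-\beta$. Since the bad primes above $P$ contribute $O(\log Y/P)$, we find
$$\log L(E)=\sum_{p\le P}\log L_p+O\big(P^{-\beta}(\log Y)^2\big).$$

Theorem 2 shows that $O(Y^5P^{-1/2})$ curves have $n>P$. The same bound holds for the pairs $(A,B)$ with a common prime factor exceeding $P$. It also holds for the area and the number of lattice points in the part of $\{T\le Y\}$ outside
$$\mathcal R=\{T\le Y,\ |\Delta|\ge Y^6/P\}.$$
Define $h_p=\Phi_p^{i\tau}$ on the part of $\Omega_p$ where $p^{v_p(n)}\le P$, and $h_p=0$ elsewhere on $\mathbb Z_p^2$. By these bounds, (2) and (3), the two sides of (7) equal, with acceptable errors,
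$$\sum_{\mathcal R\cap\mathbb Z^2}\Phi_\infty^{i\tau}\prod_{p\le P}h_p\qquad\text{and}\qquad \int_{\mathcal R}\Phi_\infty^{i\tau}\prod_{p\le P}\int_{\mathbb Z_p^2} h_p. \tag{8}$$

Write $h_p=1+g_p$, and let $e_j$ denote the elementary symmetric functions. Grouping the longer monomials by their first $k$ primes, and using $|h_p|\le1$, gives
$$\Big|\prod_{p\le P}h_p-\sum_{j<k}e_j(g)\Big|\le e_k(|g|).$$
There are at most $P^k$ monomials here. Each is bounded by $2^k$ and has a period $Q\le P^{O(k)}$. Choose $k=\lfloor c'\log Y/\log P\rfloor$, with $c'$ small enough that $(2P)^kQ^2\le Y^{1/2}$ in every case.

In the coordinates $(A/Y^2,B/Y^3)$, the gradient of $\log\Phi_\infty$ on $\mathcal R$ is at most $P^{O(1)}$. This follows by differentiating the period integrals along contours at distance $\gg P^{-1/2}$ from the rescaled roots. So the sum of $\Phi_\infty^{i\tau}$, or of $1$, over a class modulo $Q$ in $\mathcal R$ equals $Q^{-2}$ times its integral, with error $O(Y^4)$. The two expressions in (8) therefore differ by
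$$\ll Y^{9/2}+\frac{Y^5}{k!}\Big(\sum_{p\le P}\int_{\mathbb Z_p^2}|g_p|\Big)^k.$$
Each integral is $\ll\min(1,S_Y/p)$, and their sum is $O_{K'}(S_Y)$. For small $c$ the last term is $O(Y^5e^{-k})$, proving (7).

*The count.* Suppose $Y_0\le Y\le Y_J$. Let $\mu$ be the measure with a unit mass at $\log(m(E)/X)$ for each curve with $T\le Y$. Let $\nu$ be the image of the measure on $\{T\le Y\}\times\Omega$ under $\log(\Phi_\infty\Phi/X)$. Both have total mass at most $X^{5/7}\mathcal L^{O(1)}$, and both give mass $O(1)$ to $(-\infty,-2\mathcal L)$. The density of $\nu$ at $x$ is at most $CX^{5/7}e^{5x/7}$.

Take a Schwartz function $\phi\ge0$ of integral $1$, positive on $[-1,1]$, whose Fourier transform is supported in $[-1,1]$. Put $S=S_Y$ and $\phi_S(x)=S\phi(Sx)$. Fourier inversion and (7), with $K$ large, give uniformly
$$\mu*\phi_S-\nu*\phi_S\ll X^{5/7}\mathcal L^{-2}. \tag{9}$$
In particular, $\mu$ gives mass $O(X^{5/7}/S)$ to each subinterval of $[-2,2]$ of length $1/S$, as does $\nu$.

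For $x\ge-2\mathcal L$ and any fixed $b$,
$$\int_{-3\mathcal L}^0\phi_S(t-x)\,dt=\mathbf 1_{x\le0}+O_b\big((1+S|x|)^{-b}\big).$$
Integrating (9) over $[-3\mathcal L,0]$ thus shows that the masses given by $\mu$ and $\nu$ to $(-\infty,0]$ differ by $O(X^{5/7}/S)$. By (5),
$$\#\{E:T\le Y,\ m(E)\le X\}=CX^{5/7}+O\Big(X^{3/4}Y^{-1/4}+X^{5/7}\frac{\log\mathcal L}{\mathcal L}\Big). \tag{10}$$
A non-optimal curve has a rational isogeny of prime degree, and only $O(Y^3)$ curves with $T\le Y$ have one [13]. Taking $Y=Y_J$, and using (1), (6) and $c_E^2=1$, completes the proof. ∎

**Proof of Theorem 2.** First consider curves with $Y/2<T\le Y$ and $R\le\rho<2R$, where $R\le Y^\delta$ for a small absolute $\delta>0$. They have $n\ll R$ and $|\Delta|\ll nY^6/R$. By (2), prescribing $n$ places $(A,B)$ in a set of classes modulo $n^{O(1)}$ of density $\ll n^{\epsilon-1}/\operatorname{rad}n$. By (4), the number of these curves is
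$$\ll\frac{Y^5}R\sum_{n\ll R}\frac{n^\epsilon}{\operatorname{rad}n}\ll Y^5R^{-1+2\epsilon}.$$
Here and below we use the fact that $O(x^\epsilon)$ integers up to $x$ are composed of primes dividing a given positive integer of size $x^{O(1)}$.

Since $103/144>0.715$, the range $\rho>Y^\delta$ will be covered once we prove, for all $R>0$,
$$\#\{E:T\le Y,\ \rho\ge R\}\ll Y^{5+\epsilon}R^{-103/144}. \tag{11}$$
From now on, $\lesssim$ permits a factor $O_\epsilon(Y^\epsilon)$.

Call $E$ *small* if no prime $p\ge5$ has both $p^2\mid A$ and $p^3\mid B$. It suffices to prove (11) for small curves. Indeed, every curve has $(A,B)=(d^2A',d^3B')$, with $E'$ small and $d$ squarefree and prime to $6$. Write $d=d_0d_1$, where $d_0=(d,N')$. Then $T=dT'$ and $\rho\ll d^6\rho'/d_1^2$. Given $E'$, there are $\lesssim1$ choices of $d_0$. Apply (11) to $E'$ for each $d_1$ and each dyadic range of $d_0$. The resulting extra factor is $\ll d_1^{-103/72}$, which is summable.

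*Two binary forms.* For a small curve, define integers $k_p$ as follows.

- If $p\ge5$, $p\nmid A$ and $p^2\mid\Delta$, put $k_p=v_p(\Delta)$.
- If $p\ge5$, $p\mid A$ and $p^2\mid B$, put $k_p=v_p(\Delta)-1$. This is $2$ when $p\,\|\,A$. Otherwise it is $3$, and $p^2\,\|\,B$.
- If $p=2,3$, let $k_p$ be the largest multiple of $6$ not exceeding $\max(0,v_p(\Delta)-50)$.

In all other cases put $k_p=0$. Set
$$v=\prod p^{k_p},\quad q=\prod p^{\lfloor k_p/2\rfloor},\quad z=\prod p^{\lfloor k_p/3\rfloor},\quad r=\operatorname{rad}v,$$
$$u=|\Delta|/v,\qquad s=v/q^2,\qquad w=|\Delta|/z^3.$$
Then $N\asymp ur$, and $s$ is a squarefree divisor of $q$. Let $r_2,r_3,r',r'',e$ be the products of the primes for which $k_p$ lies, respectively, in
$$\{2\},\quad\{3\},\quad\{4,6,8,\dots\},\quad\{6,9,12,\dots\},\quad\{5,8,11,\dots\}.$$
Comparing exponents gives
$$usr'\asymp N/r_2,\qquad wr''\asymp Nr_2e/r_3. \tag{12}$$
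Restrict $T$ and these twelve integers to dyadic ranges. There are $\lesssim1$ resulting classes of curves. Let $\mathcal N$ count the curves in one class. It is enough to show that
$$\mathcal N\lesssim N^{5/6}\rho^{17/144}=T^5\rho^{-103/144}. \tag{13}$$

Choose an integer $t$ with $t\equiv0\pmod{p^{k_p}}$ at primes of the second kind, and $t\equiv t_0=-3B/2A\pmod{p^{k_p}}$ at the other primes dividing $v$. Write $f(x+t)=x^3+ax^2+bx+c$. The identities
$$f'(t_0)=\frac{\Delta}{4A^2},\qquad f(t_0)=-\frac{B\Delta}{8A^3}$$
show that $p^{k_p}\mid b,c$ at primes of the first and third kinds. For the first kind, $p\nmid a$. For the third kind with $k_p>0$, primitivity gives $v_p(4A^3)=v_p(27B^2)\le13$. Then $3t_0^2=f'(t_0)-A$ shows that $t_0$ is integral and that $v_p(a)\le3$.

Checking the second kind directly, we find that $v\mid b^2-4ac$ and that all the fractions in
$$F=qx^3+ax^2y+\frac bqxy^2+\frac c{q^2}y^3,$$
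$$G=3zx^4+4ax^3y+6\frac bzx^2y^2+12\frac c{z^2}xy^3+\frac{4ac-b^2}{z^3}y^4$$
are integers. These forms satisfy $F(x,1)=q^{-2}f(qx+t)$ and $G(x,1)=z^{-3}\psi(zx+t)$, where $\psi=3x^4+6Ax^2+12Bx-A^2$. Either form determines $E$, even after a substitution $x\mapsto x+jy$. The use of such forms goes back to Mordell [17], and they appear in related counts in [19] and [5].

We have $|\operatorname{disc}F|=us$. Writing $G=\sum\binom4ig_ix^{4-i}y^i$, the $g_i$ are integers, and the invariants of $G$ are
$$I=g_0g_4-4g_1g_3+3g_2^2=0,$$
$$J=g_0g_2g_4+2g_1g_2g_3-g_0g_3^2-g_1^2g_4-g_2^3=\pm w.$$

*Counting classes of forms.* There are $O(us)$ classes of integral cubic forms under $\mathrm{SL}_2(\mathbb Z)$ with $0<|\operatorname{disc}|\ll us$ [20]. We show that there are $O(w^{1+\epsilon})$ classes of quartics as above with $I=0$ and $0<|J|\ll w$.

Such a quartic has negative discriminant, and hence a real root. Moving this root to infinity shows that it is $\mathrm{SL}_2(\mathbb R)$-equivalent to $|J|^{1/3}(\pm4x^3y\pm y^4)$. Using a Siegel set, we may therefore choose in each integral class a form with $g_i\ll w^{1/3}\sigma^{i-2}$, for some $\sigma\gg1$.

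If $g_0=0$, then $0<|g_1|\ll w^{1/3}$. After a translation, $0\le g_2<2|g_1|$. Now $I=0$ determines $g_3$, and the bound on $J$ leaves $O(w/g_1^2)$ values of $g_4$. This gives $O(w\log 2w)$ classes.

If $g_0\ne0$, then $\sigma\ll w^{1/6}$, so $g_0,g_1,g_2\ll w^{1/3}$ and $g_3\ll w^{1/2}$. When $g_1g_3g_4=0$, the equation $I=0$ and the divisor bound give $O(w^{5/6+\epsilon})$ forms. Otherwise choose $g_2$ and the product $g_0g_4\ll w^{2/3}$, in $O(w)$ ways. These determine $g_1g_3$, and the divisor bound proves the claim.

*Counting curves for one class.* Let $(H,\ell,\ell_0)$ be either $(F,q,r_2)$ or $(G,z,r_3)$. Fix a form $H_0$ and an integer $\ell'$. We claim that the number of our curves with $H$ equivalent to $H_0$ and $\ell/\ell_0=\ell'$ is
$$\lesssim1+\ell_0/T. \tag{14}$$
Write $H=H_0\circ\gamma$. The first column $\xi$ of $\gamma$ is a primitive vector, and it determines the curve.

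We have $\ell'\mid H_0(\xi)$. If $p^j\,\|\,\ell'$, there are $O(1)$ possibilities for $\xi$ in $\mathbb P^1(\mathbb Z/p^j\mathbb Z)$. At primes of the first and third kinds, this follows from Hensel's lemma and our bounds for $v_p(a)$. A prime of the second kind occurs only when $H=F$ and $k_p=3$. In that case $j=1$, and $H_0\not\equiv0\pmod p$ because $c/q^2$ is a unit. Thus $\xi$ lies in one of $\lesssim1$ lattices of index $\ell'$.

Factor $H_0=\prod L_i$ over $\mathbb C$. If $\theta_i$ are the corresponding roots of $f$ or $\psi$, then
$$|L_i(\xi)L_j(\xi)|=\frac{\ell\,|\det(L_i,L_j)|}{|\theta_i-\theta_j|}.$$
All the root differences lie between $(2T)^{-O(1)}$ and $O(T)$, and at least one is $\gg T$. Since $L_i^2=(L_iL_j)(L_iL_k)/(L_jL_k)$, each $|L_i(\xi)|$ lies in one of $O(\log 2T)$ dyadic ranges.

Fix these ranges, a pair $i,j$ with $|\theta_i-\theta_j|\gg T$, and the lattice. Any two remaining vectors satisfy
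$$|\det(\xi,\xi')|=\frac{|L_i(\xi)L_j(\xi')-L_j(\xi)L_i(\xi')|}{|\det(L_i,L_j)|}\ll\frac\ell T .$$
Unless they are all proportional, choosing a pair of maximal determinant places them in a centred parallelogram of area $O(\ell/T)$. This contains $O(1+\ell/(\ell'T))$ pairwise nonproportional vectors of the lattice, which proves (14).

For $H=F$, every prime factor of $\ell'$ divides $r'\operatorname{disc}H_0$, so there are $\lesssim r'$ choices of $\ell'$. For $H=G$, every prime factor divides $r''J(H_0)$, so there are $\lesssim r''$ choices. By (12) and (14),
$$\mathcal N\lesssim\frac N{r_2}+\frac NT,\qquad \mathcal N\lesssim\frac{Nr_2e}{r_3}+\frac{Nr_2e}T.$$
Take the geometric mean of $N/r_2$ and $Nr_2e/r_3$ with weights $5/6,1/6$, and that of $N/r_2$ and $Nr_2e/T$ with weights $2/3,1/3$. Since $T\gg(r_3e)^{1/2}$, we obtain
$$\mathcal N\lesssim N/T+\Theta,\qquad \Theta=Nr_2^{-1/3}r_3^{-1/6}e^{1/6}. \tag{15}$$

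*Counting curves for one value of $v$.* We next show that the number of our curves with a fixed $v$ is
$$\lesssim u/T+\sqrt{us}+T+\sqrt q. \tag{16}$$
The argument adapts Elkies' use of symmetric squares of plane lattices [11]. See also Young [24] for the case $v=1$.

Write $F=qx^3+yQ_F(x,y)$, so that $s\mid\operatorname{disc}Q_F$. Since $s\mid q$, this condition is preserved by integer translations of $F$. The roots of $F(x,1)$ have diameter $\asymp T/q$. The closest two, $x_1$ and $x_2$, therefore satisfy
$$|x_1-x_2|+|\operatorname{Im}x_1|\ll\sqrt{us}/T^2.$$
Using fixed representatives of the dyadic ranges of $T$ and $u$, put
$$K=\min\big(T^2/\sqrt{us},\ T+\sqrt q\big),\qquad Z=T+q/K,\qquad W=Z/K.$$
If the first term gives the minimum, then $W\ll\sqrt{us}/T$, because $q^2us\ll T^6$. Otherwise $W\ll1$. In either case, (16) will follow from the bound
$$\lesssim K(1+W)^2(1+W/s). \tag{17}$$

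Suppose that $K\ge1$. Translate so that $0\le\operatorname{Re}x_1<1$, and fix $j=\lfloor K\operatorname{Re}x_1\rfloor$. With $\zeta=j/K$, the coefficients of $(x-\zeta)^2$, $x-\zeta$ and $1$ in $F(x,1)$ are $O(Z)$, $O(Z/K)$ and $O(Z/K^2)$. Hence, for two forms with the same $j$, the integral quadratic form $Q=Q_F-Q_{F'}$ satisfies
$$|Q(x,y)|\ll W\|(x,y)\|^2,\qquad \|(x,y)\|^2=K(x-\zeta y)^2+y^2/K.$$
This norm has determinant $1$. So $\mathbb Z^2$ has a reduced basis with squared lengths $1/\sigma_j$ and $O(\sigma_j)$, where $\sigma_j\gg1$. In that basis the coefficients of $Q$ are $O(W/\sigma_j)$, $O(W)$ and $O(W\sigma_j)$.

Fix $F'$ and choose the two outer coefficients of $Q$. The condition $s\mid\operatorname{disc}Q_F$ leaves at most $2^{\omega(s)}$ classes modulo $s$ for the middle coefficient. The number of forms for this $j$ is therefore
$$\lesssim\sigma_j(1+W)^2(1+W/s).$$
Let $(h,l)$ be the shortest vector, with $l\ge0$. If $l=0$, then $\sigma_j\le1$. Otherwise $l\ll\sqrt K$, $|h|\ll l$, and
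$$\sigma_j=\frac K{l^2}\cdot\frac1{1+(j-Kh/l)^2}.$$
Summing this expression over $j$, then $h$, then $l$ gives $\sum_j\sigma_j\ll K\log2K$. This proves (17) when $K\ge1$.

If $K<1$, each curve supplies $\gg1/K$ distinct translates of $F$ with $x_1,x_2\ll1/K$. The coefficients of $Q_F$ are then $O(Z)$, $O(W)$ and $O(Z/K^2)$. The same congruence leaves $\lesssim W^2(1+W/s)$ forms, and (17) follows again.

*Combining the bounds.* There are $\lesssim r$ choices of $v$. Thus (15) and (16) give
$$\mathcal N\lesssim\frac NT+\sum_{i=1}^3\min(\Theta,U_i),\qquad U_1=\sqrt{Nrs},\quad U_2=r(N\rho)^{1/6},\quad U_3=r\sqrt q.$$
The term $N/T=N^{5/6}\rho^{-1/6}$ satisfies (13). For the others, write
$$\rho\asymp\kappa\prod_{p\mid v}p^{k_p-1},\qquad \kappa=T^6/|\Delta|\gg1.$$
Bound the three minima by the geometric means in the table. Up to a bounded factor, each mean is $N^{5/6}$ times a product over $p\mid v$, and the second has an additional factor $\kappa^{1/30}$. The entries are the exponents of $p$, according to $k=k_p$.

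| | $k=2$ | $k=3$ | $k=4$ | $k=5$ | $k\ge6$ |
|---|---|---|---|---|---|
| $\Theta^{2/3}U_1^{1/3}$ | $-1/18$ | $2/9$ | $1/6$ | $4/9$ | $\le4/9$ |
| $\Theta^{4/5}U_2^{1/5}$ | $-1/30$ | $2/15$ | $3/10$ | $7/15$ | $\le(k+9)/30$ |
| $\Theta^{5/6}U_3^{1/6}$ | $-1/36$ | $1/9$ | $1/3$ | $17/36$ | $\le11/36+k/24$ |

Every entry is at most $17(k-1)/144$. This proves (13), and with it Theorem 2. ∎

**Proof of Corollary 3.** The first assertion follows by applying Theorem 1 to $\mathcal M(m)-\mathcal M(m-1)$. Summing it over powers of two shows that only $O(X^{5/7}\log\log X/\log X)$ curves with $m_E\le X$ have no odd prime dividing $m_E$.

The congruence number of $E$ is the largest modulus to which its newform is congruent to an orthogonal cusp form in $S_2(\Gamma_0(N),\mathbb Z)$. By Ribet's theorem [1], $m_E$ divides this number, and the second assertion follows. ∎

**Proof of Corollary 4.** Bhargava and Shankar's bound for the average size of $2$-Selmer groups [3] gives $\sum_{T\le Y}2^{\operatorname{rank}E}\ll Y^5$. For curves with $Y_{j-1}<T\le Y_j$, use the inequality $\operatorname{rank}E\le6j+2^{\operatorname{rank}E-6j}$. This gives
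$$\sum_{m(E)\le X}\operatorname{rank}E\ll X^{5/7}+\sum_{j\ge1}\big(jn_j+2^{-j}X^{5/7}\big).$$
The terms $jn_j$ with $j>J$ are covered by (6). For $j\le J\ll\log\mathcal L$, formula (10) gives
$$n_j\ll X^{5/7}\Big(2^{-j/4}+\frac{\log\mathcal L}{\mathcal L}\Big).$$
The total is therefore $O(X^{5/7})$. Since $m(E)\le m_E$ and $\mathcal M(X)\gg X^{5/7}$, the corollary follows. ∎

**References**

1. A. Agashe, K. Ribet and W. Stein, *The modular degree, congruence primes, and multiplicity one*, in Number Theory, Analysis and Geometry, Springer, 2012.
2. F. Bars, *Bielliptic modular curves*, J. Number Theory 76 (1999).
3. M. Bhargava and A. Shankar, *Binary quartic forms having bounded invariants, and the boundedness of the average rank of elliptic curves*, Ann. of Math. 181 (2015).
4. K. Česnavičius, *The Manin constant in the semistable case*, Compos. Math. 154 (2018).
5. S. Chan and P. Koymans, *Counting elliptic curves by discriminant*, arXiv:2611.31390.
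6. Z. Chi, S. Liu and P. Nie, *On the Manin constant*, arXiv:2610.25672.
7. A. Cowan, *Conductor distributions of elliptic curves*, arXiv:2408.09745.
8. M. Derickx, D. Jeon, Y. Kwon and P. Orlić, *$D$-elliptic modular curves $X_0(N)$*, arXiv:2609.24363.
9. W. Duke and E. Kowalski, *A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations*, with an appendix by D. Ramakrishnan, Invent. Math. 139 (2000).
10. B. Edixhoven, *On the Manin constants of modular elliptic curves*, in Arithmetic Algebraic Geometry, Birkhäuser, 1991.
11. N. Elkies, *Rational points near curves and small nonzero $|x^3-y^2|$ via lattice reduction*, in Algorithmic Number Theory (Leiden), Springer, 2000.
12. S. Gelbart and H. Jacquet, *A relation between automorphic representations of GL(2) and GL(3)*, Ann. Sci. École Norm. Sup. 11 (1978).
13. D. Grant, *A formula for the number of elliptic curves with exceptional primes*, Compos. Math. 122 (2000).
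14. A. Granville and K. Soundararajan, *The distribution of values of $L(1,\chi_d)$*, Geom. Funct. Anal. 13 (2003).
15. K. Jeong, G. Oh and J. Park, *Counting elliptic curves over $\mathbb Q$ by conductor*, arXiv:2612.24983.
16. E. Kowalski and P. Michel, *Zeros of families of automorphic $L$-functions close to 1*, Pacific J. Math. 207 (2002).
17. L. J. Mordell, *Diophantine Equations*, Academic Press, 1969.
18. M. R. Murty, *Bounds for congruence primes*, Proc. Sympos. Pure Math. 66, Part 1 (1999).
19. A. N. Shankar, A. Shankar and X. Wang, *Large families of elliptic curves ordered by conductor*, Compos. Math. 157 (2021).
20. T. Shintani, *On Dirichlet series whose coefficients are class numbers of integral binary cubic forms*, J. Math. Soc. Japan 24 (1972).
21. K. Soundararajan, *The number of imaginary quadratic fields with a given class number*, Hardy–Ramanujan J. 30 (2007).
22. M. Watkins, *Computing the modular degree of an elliptic curve*, Experiment. Math. 11 (2002).
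23. M. Watkins, *Explicit lower bounds on the modular degree of an elliptic curve*, arXiv:math/0408126.
24. M. P. Young, *The number of solutions to Mordell's equation in constrained ranges*, Mathematika 61 (2015).
25. D. Zagier, *Modular parametrizations of elliptic curves*, Canad. Math. Bull. 28 (1985).
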